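\documentclass[a4paper,10pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\R{\mathbb{R}}
\let\e=\varepsilon
\def\dev{\operatorname{div}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}

\title{Propagation of chaos in the Kac model for the Landau equation under entropy and energy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove propagation of chaos in the Kac model for the Landau--Coulomb equation, for chaotic
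initial laws whose entropy and energy per particle are merely bounded. The limiting initial
density may be any bounded density of finite energy, any such density in the critical weighted
space $L^{3/2}$ in place of $L^\infty$, or a generic density of finite energy and entropy.
For independent initial velocities and the conservative model, the convergence is in $L^1$ and
uniform in time. The proof rests on uniqueness theorems for H-solutions and for the Landau
hierarchy.
\end{abstract}

\section{Introduction}

M. Kac \cite{Kac} proposed to derive the homogeneous Boltzmann equation from a random collision
process for $N$ velocities, by showing that the independence of the particles persists as
$N\to\infty$. The corresponding model for the Landau equation with Coulomb interaction is due
to Miot, Pulvirenti and Saffirio \cite{MPS}. The law $W^N(t)$ of the velocities
$(v_1,\dots,v_N)\in\R^{3N}$ evolves according to
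\begin{equation}\label{master}
\partial_tW^N=\frac1N\sum_{k<l}(\nabla_{v_k}-\nabla_{v_l})\cdot
\big[a^N(v_k-v_l)(\nabla_{v_k}-\nabla_{v_l})W^N\big]+\nu_N\Delta W^N,
\end{equation}
where
\[
a(z)=\frac1{|z|}\Big(\mathbb I-\frac{z\otimes z}{|z|^2}\Big),\qquad a^N(z)=\alpha_N(|z|)\,a(z).
\]
The cut-off $\alpha_N$ is smooth, takes values in $[0,1]$, vanishes near $0$ and equals $1$ on
$[r_N,\infty)$. We assume $r_N\to0$ and $0\le\nu_N\to0$. The model of \cite{MPS} has $r_N=2/N$
and $\nu_N=1/N$. For $\nu_N=0$ the process conserves momentum and energy.

As $N\to\infty$, the $j$-particle marginals $f_j^N$ of $W^N$ formally solve the Landau hierarchy
\begin{equation}\label{hier}
\partial_tf_j=C_{j+1}f_{j+1}:=\sum_{k=1}^j\nabla_{v_k}\cdot\int a(v_k-v_{j+1})
(\nabla_{v_k}-\nabla_{v_{j+1}})f_{j+1}\,dv_{j+1}.
\end{equation}
Its factorized solutions $f^{\otimes j}$ are given by the Landau equation
\begin{equation}\label{landau}
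\partial_tf=\dev(A_f\nabla f-b_ff),\qquad A_f=a*f,\quad b_f=\dev A_f .
\end{equation}
Propagation of chaos is the statement that $f_j^N(t)\to f(t)^{\otimes j}$ at all times if this
is so at time zero.

The main theorem of \cite{MPS} requires only bounds on the entropy and the energy per particle.
It gives the convergence of a subsequence to some weak solution of \eqref{hier}, and leaves
factorization open for lack of uniqueness. Later progress has relied on much more regular data.
Guillen and Silvestre \cite{GS} proved that the Fisher information decreases along
\eqref{landau}, and Carrillo and Guo \cite{CG} extended this to the particle system.
Propagation of chaos was then obtained for $W^N(0)=f_0^{\otimes N}$ in three works.
Feng and Wang \cite{FW1} assume that $f_0$ is bounded, with a finite weighted Fisher information
and a moment of order $>6$. Tabary \cite{T1} assumes a finite Fisher information and a moment
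of order $>15$. Recently Feng and Wang \cite{FW2} obtained rates, also uniformly in time, when
$f_0$ has a Gaussian upper bound and $|\nabla^k\log f_0|\le C(1+|v|)^k$ for $k=1,2$.
Both \cite{FW1} and \cite{T1} point out that uniqueness for \eqref{hier} is open.

Our purpose is to prove propagation of chaos under the bounds of \cite{MPS}. Write
$H(f)=\int f\log f$, $S(W^N)=H(W^N)/N$ and $\jv=(1+|v|^2)^{1/2}$. Let $\cX$ be the set of
probability densities on $\R^3$ with finite energy and entropy. It is complete for the norm
$\|\jv^2f\|_{L^1}+\|f\|_{L\log L}$. Our assumptions on the initial laws are:
\begin{enumerate}
\item $W^N(0)$ is a symmetric probability density;
\item $S(W^N(0))\le C$ and $\int|v|^2f_1^N(0)\le C$;
\item $f_j^N(0)\to f_0^{\otimes j}$ weakly for every $j$, where $f_0\in\cX$.
\end{enumerate}
The first two are those of \cite{MPS}, and the third is the definition of chaos.

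We next specify the meaning of \eqref{hier} and \eqref{landau}. Put $z=v_1-v_2$ and
$X=z\times(\nabla_{v_1}-\nabla_{v_2})$. The entropy dissipation of a probability measure $G$
on $\R^{3j}$, $j\ge2$, is
\begin{equation}\label{defD}
\cD(G)=\frac12\sup\Big\{\int\big(2X\cdot\Psi-|z|^3|\Psi|^2\big)dG:\
\Psi\in C_c^\infty(\R^{3j}\setminus\{z=0\};\R^3)\Big\}.
\end{equation}
For smooth $G$ it equals $\frac12\int|z|^{-3}|XG|^2/G$. We set $D(g)=\cD(g\otimes g)$.
Fix a smooth non-increasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put
$\chi_\delta=\chi(\cdot/\delta)$. Let $C_{j+1}^\delta$ be the operator $C_{j+1}$ with $a(z)$
replaced by $(1-\chi_\delta(|z|))a(z)$.

An \emph{admissible solution} of \eqref{hier} on $[0,T]$ is a family of weakly continuous curves
$f_j(t)$ of symmetric probability measures, each $f_j$ a marginal of $f_{j+1}$, such that
$f_1(0)$ has finite energy, $\int_0^T\sup_j\cD(f_j(t))\,dt<\infty$, and
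\begin{equation}\label{weak}
\int\varphi f_j(t)-\int\varphi f_j(0)=\lim_{\delta\to0}\int_0^tds\int\varphi\,
C^\delta_{j+1}f_{j+1}(s),\qquad\varphi\in C_c^\infty(\R^{3j}).
\end{equation}
An \emph{H-solution} of \eqref{landau} on $[0,T]$ is a weakly continuous curve $g(t)$ of
probability measures, with finite initial energy and $\int_0^TD(g(t))\,dt<\infty$, such that
\eqref{weak} holds for $j=1$ with $f_1=g$ and $f_2=g\otimes g$. This class contains Villani's
H-solutions \cite{V}. Note that we impose no entropy inequality.

Every $f_0\in\cX$ has a global H-solution (Lemma \ref{lem:exist}). Let $\cU$ be the set of
$f_0\in\cX$ which have only one H-solution on each interval $[0,T]$.

\begin{theorem}\label{thm:main}
\emph{(i)} The set $\cU$ is a dense $G_\delta$ subset of $\cX$. It contains every $f_0\in\cX$
such that
\[
f_0\in L^\infty(\R^3)\qquad\text{or}\qquad\jv^3f_0\in L^{3/2}(\R^3).
\]

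\noindent\emph{(ii)} Let $f_0\in\cU$ and let $f$ be its H-solution. Then $(f^{\otimes j})_j$ is
the only admissible solution of \eqref{hier} with datum $(f_0^{\otimes j})_j$. Under assumptions
1--3, for every $j$ and along the whole sequence,
\[
f_j^N(t)\to f(t)^{\otimes j}\quad\text{weakly, locally uniformly in }t\ge0 .
\]

\noindent\emph{(iii)} Suppose in addition that $S(W^N(0))\to H(f_0)$ and
$\int|v|^2f_1^N(0)\to\int|v|^2f_0$, as is the case for $W^N(0)=f_0^{\otimes N}$.
If $\nu_NT_N\to0$, then for every $j$
\[
\sup_{0\le t\le T_N}\Big(\|f_j^N(t)-f(t)^{\otimes j}\|_{L^1}+|S(W^N(t))-H(f(t))|\Big)\to0 .
\]
When $\nu_N=0$ the supremum may be taken over all $t\ge0$.
\end{theorem}

We are not able to prove that $\cU=\cX$. For the remaining data we have the following.

\begin{theorem}\label{thm:general}
Under assumptions 1 and 2, every subsequence of $(f_j^N)_j$ has a further subsequence converging
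to an admissible solution of \eqref{hier}. Every admissible solution on $[0,T]$ has the form
\[
f_j(t)=\int g(t)^{\otimes j}\,\Pi(dg),
\]
with $\Pi$ a probability measure on H-solutions. If $f_0\in\cX$ and $\int\jv^9f_0<\infty$, then
every H-solution starting from $f_0$ is bounded on $[\tau,T]\times\R^3$ for all $\tau>0$, and two
of them that agree at some positive time agree at all later times.
\end{theorem}

\begin{remark}
By H\"older's inequality, $\cU$ contains all $f_0\in L^p$, $p>3/2$, with a moment of order
$\frac92\frac{p-1}{p-3/2}$. So part (i) covers the data of \cite{FW1,T1,FW2}. Unlike \cite{FW2},
we obtain no rate of convergence. The particle system enters the proof only through the weak
form of \eqref{master} and the relations \eqref{Nenergy}--\eqref{Nentropy} below. The theorems
therefore also apply to any solution with these properties when $\alpha_N$ does not vanish near
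$0$, including the case $\alpha_N\equiv1$ of \cite{CG,FW1,FW2}.
\end{remark}

We close this section with some comments on part (i). Uniqueness for \eqref{landau} was known
when both solutions have integrability beyond what the entropy dissipation provides: see
Fournier \cite{F} and, for critical spaces, He, Ji and Luo \cite{HJL} and Gualdani and Sun
\cite{GuS}. Tabary \cite{T2} proved uniqueness among H-solutions satisfying the entropy
inequality, for smooth data with two-sided Maxwellian bounds.

The main new step here is that every H-solution is renormalized (Proposition \ref{prop:renorm}).
This follows from a commutator estimate in the manner of DiPerna and Lions \cite{DL}.
It allows us to use convex functionals of linear growth, related to the truncated entropies of
\cite{GGIV}. With these we extend to H-solutions a smoothing effect in weighted $L^{3/2}$ that
Golding, Gualdani and Loher \cite{GGL} found for smooth solutions. The Fisher information of the
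particle system is never used.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}

\subsection{Preliminaries}

\noindent\textbf{Notations.} For two particles we write $(v,w)$ for $(v_1,v_2)$, so that $z=v-w$.
We set
\[
\Lambda_g=|\cdot|^{-2}*g,\qquad I(g)=\int\jv^{-3}|\nabla\sqrt g|^2 .
\]
Since $\dev a=-2z/|z|^3$, we have, for a probability density $g$,
\begin{equation}\label{coeff}
\dev b_g=-8\pi g,\qquad|\nabla A_g|+|b_g|\le C\Lambda_g,\qquad|A_g|\le C\Lambda_g^{1/2}.
\end{equation}

The three fields in $X$ are divergence free and commute with functions of $|z|$. Moreover
$(\nabla_v-\nabla_w)\cdot a(z)(\nabla_v-\nabla_w)=|z|^{-3}X\cdot X$. By \eqref{defD}, $\cD$ is
weakly lower semicontinuous. If $\cD(G)<\infty$, the Riesz theorem gives a field $q$ with
\begin{equation}\label{q}
XG=qG,\qquad\cD(G)=\frac12\int|z|^{-3}|q|^2dG .
\end{equation}
With $q=0$ on $\{z=0\}$, the first identity holds in distributions on the whole space, as one
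sees by multiplying test functions by $1-\chi_\delta(|z|)$.

For $\varphi\in C_c^\infty(\R^3)$ let $\bar\varphi=\varphi(v)+\varphi(w)$, so that
$X\bar\varphi=z\times(\nabla\varphi(v)-\nabla\varphi(w))$. Set
\[
Q_\delta(g,\varphi)=\int\varphi\,C_2^\delta(g\otimes g)
=\frac12\iint(1-\chi_\delta(|z|))\,|z|^{-3}X\cdot X\bar\varphi\ dg\,dg .
\]
This is weakly continuous in $g$, and its integrand is bounded by $C\|D^2\varphi\|_\infty/\delta$.
If $D(g)<\infty$, then as $\delta\to0$ it converges to
\[
Q(g,\varphi)=-\frac12\iint|z|^{-3}q\cdot X\bar\varphi\ dg\,dg ,
\]
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{Qbound}
|Q|^2\le C\|\nabla\varphi\|_\infty\|D^2\varphi\|_\infty D(g),\qquad
|Q-Q_\delta|^2\le C\delta\|D^2\varphi\|_\infty^2D(g).
\end{equation}
Thus H-solutions satisfy $\frac d{dt}\int\varphi\,g=Q(g,\varphi)$.

\begin{lemma}\label{lem:compact}
H-solutions conserve momentum and energy. A sequence of H-solutions on $[0,T]$ with bounded
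energy and $\int_0^TD\le m$ has a subsequence converging weakly, uniformly in time, to an
H-solution with $\int_0^TD\le m$.
\end{lemma}

\begin{proof}
Take $\varphi=p(v)\chi_R(|v|)$ with $p=v^i$ or $p=|v|^2$. Then $D^2\varphi$ is bounded uniformly
in $R\ge1$, and $X\bar\varphi=0$ for $|v|,|w|<R$. By dominated convergence, the time integrals of
$Q_1$ and of $Q-Q_1$ both tend to $0$ as $R\to\infty$. This gives the conservation laws.

In the second statement, tightness follows from the energy bound and equicontinuity from the first
inequality in \eqref{Qbound}. The bound on $\int D$ passes to the limit by Fatou's lemma. The
equation passes to the limit by the continuity of $Q_\delta$ and the second inequality in
\eqref{Qbound}.
\end{proof}

The next lemma is a version of Desvillettes' inequality \cite{D} in which the constants do not
depend on the entropy.

\begin{lemma}\label{lem:coercive}
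Every probability density has a weak neighbourhood, and a constant $c_0>0$, with the following
property. Each probability measure $g$ in this neighbourhood with $D(g)<\infty$ has a density, and
\begin{equation}\label{coercive}
A_g\ge c_0\jv^{-3}\,\mathbb I,\qquad c_0I(g)\le1+D(g).
\end{equation}
\end{lemma}

\begin{proof}
Choose $0\le\psi_1,\psi_2,\psi_3\in C_c^\infty$ concentrated near three non-collinear points of
the support of the given density. On a small neighbourhood, the masses $\mu_i=\int\psi_idg$ are
bounded below, and the points $p_i=\mu_i^{-1}\int w\psi_idg$ are uniformly non-collinear. Taking
differences, we get $|\xi|\le C\max_i|(v-p_i)\times\xi|$ for all $v,\xi\in\R^3$. Now
\[
|\mu_i(v-p_i)\times\xi|^2=\Big|\int\psi_i(w)\,z\times\xi\,dg(w)\Big|^2
\le C\jv^3A_g(v)\xi\cdot\xi ,
\]
which proves the first inequality.

Next multiply $X(g\otimes g)=q\,g\otimes g$ by $\psi_i(w)$ and integrate in $w$. We obtain
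\[
\mu_i(v-p_i)\times\nabla g=\Big(\int(q\psi_i-z\times\nabla\psi_i)\,dg(w)\Big)g .
\]
Taking differences again, $\nabla g=\varsigma g$ for a vector field $\varsigma$ with
\begin{equation}\label{score}
|\varsigma(v)|^2\le C\jv^2+C\jv^3\int|z|^{-3}|q|^2dg(w).
\end{equation}
Hence $g\in W^{1,1}_{loc}$, and the second inequality follows.
\end{proof}

We shall use three known results.
\begin{itemize}
\item[(A)] \cite{F} For a given initial datum, \eqref{landau} has at most one weak solution with
bounded energy in $L^1(0,T;L^\infty)$.
\item[(B)] \cite[Theorem 1.2]{GS} An initial density bounded by a Maxwellian generates a global
smooth solution, which is in the Schwartz class for $t>0$.
\item[(C)] \cite[Theorem 1.1]{Xu} A smooth, rapidly decaying solution with mass $1$, momentum $0$,
energy $3$ and initial entropy at most $H_0$ satisfies $\|f(t)\|_\infty\le C(H_0,\tau,T)$ for
$0<\tau\le t\le T$.
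\end{itemize}

\begin{lemma}\label{lem:exist}
Every $f_0\in\cX$ has a global H-solution which is bounded on $[\tau,T]\times\R^3$ for all
$0<\tau<T$.
\end{lemma}

\begin{proof}
After a translation and a scaling, $f_0$ is normalized as in (C). Approximate it by normalized
densities in $C_c^\infty$ with bounded entropy. The solutions given by (B) satisfy
$\int_0^\infty D\le C$ by the H-theorem, and (C) applies to them from time $\tau/2$ on.
We conclude by Lemma \ref{lem:compact}.
\end{proof}

This is the only place where (B) and (C) are used. For data with additional moments, global smooth
solutions were constructed earlier in \cite{GGL,Ji,DGGL}. The role of (C) is to dispense with
these moments.

\subsection{Basic estimates}

In this subsection $g$ is an H-solution whose initial datum $f_0$ is a density. We take $\tau>0$
so small that $g(t)$ stays, for $t\le\tau$, in the neighbourhood of $f_0$ given by Lemma
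\ref{lem:coercive}. Then $I=I(g(t))$ is integrable on $(0,\tau)$, and $c_0$ depends only on $f_0$.
We drop the index $g$ from $A$, $b$ and $\Lambda$.

Hardy's inequality, applied to a cut-off of $\sqrt g$, gives for $r>0$
\begin{equation}\label{hardy}
\Lambda(v)\le C(1+\jv^3I),\qquad
\sup_{B(v,r)}\Lambda\le C\Lambda(v)+C\int_{B(v,3r)}|\nabla\sqrt g|^2 .
\end{equation}
For the second bound, the mass outside $B(v,2r)$ contributes at most $4\Lambda(v)$. The mass inside
contributes at most $C\int_{B(v,3r)}(|\nabla\sqrt g|^2+r^{-2}g)$, and
$r^{-2}\int_{B(v,3r)}g\le9\Lambda(v)$.

It follows that $A$ is locally Lipschitz for a.e.\ $t$, and that
\[
\partial_tg=\dev J,\qquad J=A\nabla g-bg,\qquad\int\jv^{-3}|J|\le C(1+I).
\]
Since $\int_{B_R}\Lambda\le C_R$, we also have $\Lambda\in L^2((0,\tau)\times B_R)$ for every $R$.

We mollify with $\rho(x)=c\langle x\rangle^{-10}$, $\int\rho=1$. The point of this choice is that
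$\langle x\rangle|\nabla\rho|\le10\rho$. Put $\rho_\e=\e^{-3}\rho(\cdot/\e)$ and $g_\e=\rho_\e*g$.
Then
\[
\partial_tg_\e=\dev(A\nabla g_\e-bg_\e+R_\e),\qquad R_\e=\rho_\e*J-(A\nabla g_\e-bg_\e).
\]

\begin{lemma}\label{lem:comm}
For all $K,R>0$,
\[
\lim_{\e\to0}\int_0^\tau dt\int_{B_R\cap\{g_\e\le K\}}|R_\e|\,(1+|\nabla g_\e|)\,dv=0 .
\]
\end{lemma}

\begin{proof}
Constants may depend on $K$ and $R$. For a.e.\ $t$, both $\rho_\e*J$ and $A\nabla g_\e-bg_\e$
converge to $J$ in $L^1(B_R)$, with norms at most $C(1+I)$. So $R_\e\to0$ in
$L^1((0,\tau)\times B_R)$.

An integration by parts gives
\[
R_\e(v)=\int\big[(A(w)-A(v))\nabla\rho_\e(z)+(b(v)-2b(w))\rho_\e(z)\big]g(w)\,dw ,
\]
and therefore
\[
|R_\e(v)|\le C\int\rho_\e(z)\,\Big(\sup_{B(v,|z|)}\Lambda\Big)g(w)\,dw .
\]
For $|z|\le\sqrt\e$ we use the second bound in \eqref{hardy}. For $|z|>\sqrt\e$ we use the first,
together with $\rho_\e(z)\langle z\rangle^3\le C\e^2$. On $B_R\cap\{g_\e\le K\}$ this yields
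\[
|R_\e|\le C\Lambda+N_\e,\qquad
N_\e(v)=C\int_{B(v,3\sqrt\e)}|\nabla\sqrt g|^2+C\e^2(1+I).
\]
Note that $\int_0^\tau\int_{B_R}N_\e\le C\e^{3/2}$. On the same set,
\[
|\nabla g_\e|\le10K/\e,\qquad|\nabla g_\e|^2\le4K\,\rho_\e*|\nabla\sqrt g|^2 .
\]
By the first inequality, the contribution of $N_\e$ is $O(\e^{1/2})$. By the second,
$\one_{\{g_\e\le K\}}\nabla g_\e$ is bounded in $L^2((0,\tau)\times B_R)$. Finally
$\min(|R_\e|,C\Lambda)\to0$ in that space, by dominated convergence.
\end{proof}

For a function $\beta(t,v,s)$ we denote $s$-derivatives by primes and set
\[
\cF[\beta]=\partial_t\beta+A:D_v^2\beta+2b\cdot\nabla_v\beta+8\pi g\,(s\beta'-\beta).
\]
All the derivatives here are partial derivatives. Unless otherwise stated, they are evaluated at
$s=g(t,v)$.

\begin{proposition}\label{prop:renorm}
Let $\beta$ be smooth on $[0,\tau]\times\R^3\times[0,\infty)$, convex and non-decreasing in $s$,
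with $\beta(t,v,0)=0$ and $|\partial_t\beta|+|\nabla_v\beta|+|D^2_v\beta|\le Cs$. Assume that, for
$s$ larger than some constant $K_*$, $\beta'$ equals a function $L_*(t)$ of time alone. Then
$\cF[\beta]$ is integrable, and for a.e.\ $t\in(0,\tau)$
\[
\int\beta(t,v,g(t))+\int_0^t\!\!\int\beta''A\nabla g\cdot\nabla g
\le\int\beta(0,v,f_0)+\int_0^t\!\!\int\cF[\beta].
\]
\end{proposition}

\begin{proof}
Let $\gamma=L_*s-\beta$, which is independent of $s$ for $s\ge K_*$. Let $\zeta=\chi_R(|v|)$ and
$\Gamma=\zeta\gamma$. We write $\nabla[\,\cdot\,]$ for the gradient after the substitution
$s=g_\e$. Then
\[
\frac d{dt}\int\Gamma(t,v,g_\e)=\int\partial_t\Gamma
-\int(A\nabla g_\e-bg_\e+R_\e)\cdot\nabla[\Gamma'].
\]
Since $|\nabla[\Gamma']|\le C(1+|\nabla g_\e|)\one_{B_{2R}\cap\{g_\e\le K_*\}}$, the time integral
of the term with $R_\e$ tends to $0$ by Lemma \ref{lem:comm}. In the other terms we insert
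\[
\nabla g_\e\otimes\nabla_v\Gamma'=\nabla[\nabla_v\Gamma]-D_v^2\Gamma,\qquad
g_\e\nabla[\Gamma']=\nabla[s\Gamma'-\Gamma]+\nabla_v\Gamma ,
\]
and integrate by parts, using $\dev A=b$ and $\dev b=-8\pi g$. Their sum is
\[
\int\big(\cF[\Gamma]+\zeta\beta''A\nabla g_\e\cdot\nabla g_\e\big)\Big|_{s=g_\e}.
\]
The functions $\Gamma$, $\partial_t\Gamma$, $\nabla_v\Gamma$, $D_v^2\Gamma$ and $s\Gamma'-\Gamma$
are bounded and compactly supported in $v$. Let $\e\to0$, using dominated convergence, and Fatou's
lemma for the non-negative last term. Whenever $g(t)$ is a density, we get
\[
\int\Gamma(t,v,g(t))-\int\Gamma(0,v,f_0)\ge\int_0^t\!\!\int
\big(\cF[\Gamma]+\zeta\beta''A\nabla g\cdot\nabla g\big).
\]
Now $\gamma$, $\partial_t\gamma$, $\nabla_v\gamma$, $D_v^2\gamma$ and $s\gamma'-\gamma$ are all
bounded by $C\min(s,K_*)$. Also $\int(|A|+|b|)\min(g,K_*)\le C$, because the convolution of
$\min(g,K_*)$ with $|z|^{-1}+|z|^{-2}$ is bounded. So we may let $R\to\infty$. Since $\int g=1$
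and $\cF[\gamma]=\dot L_*g-\cF[\beta]$, the claim follows.
\end{proof}

\begin{corollary}\label{cor:bounded}
If $f_0$ is bounded, then $g$ is bounded on some interval $[0,\tau']$ with $\tau'>0$.
\end{corollary}

\begin{proof}
Let $\dot K=8\pi(K+1)^2$ with $K(0)=\|f_0\|_\infty$, and take $\tau'\le\tau$ smaller than the
blow-up time of $K$. Let $\theta$ be smooth and convex, zero on $(-\infty,0]$, positive on
$(0,\infty)$, with $\theta'=1$ on $[1,\infty)$. For $\beta=\theta(s-K(t))$ we have
$s\beta'\le(K+1)\beta'+\beta$. Hence
\[
s(s\beta'-\beta)\le(K+1)^2\beta'+(K+1)\beta,\qquad\cF[\beta]\le8\pi(K+1)\beta .
\]
Proposition \ref{prop:renorm} and Gronwall's lemma give $\int\beta=0$, that is, $g(t)\le K(t)$.
\end{proof}

For unbounded data, we use a functional that becomes infinite at a decreasing level $K(t)$. We make
it admissible in Proposition \ref{prop:renorm} by capping its slope at a value $L(t)$, which is
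sent to infinity at the end.

\begin{proposition}\label{prop:critical}
Let $\jv^3f_0\in L^{3/2}$. For every sufficiently small $\lambda>0$ there is
$\tau'\in(0,\lambda]$ such that
\begin{equation}\label{critical}
g(t)\le\frac\lambda t,\qquad\int\jv^{9/2}g(t)^2\le2\Big(\frac\lambda t\Big)^{1/2},
\qquad0<t\le\tau'.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the functional.} Let $\omega=\jv^{9/2}$, $\lambda\le1$, $\kappa\ge1$, and
$t,t_0\le\lambda/(4\kappa)$ with $t_0>0$. Put
\[
K(t)=\frac\lambda{t+t_0}\ge2\kappa,\qquad\Phi_0(s)=\frac{s^2}{(\kappa+s)^{1/2}},\qquad
\Phi(t,s)=\frac{\Phi_0(s)}{(1-s/K)^2}\quad(0\le s<K).
\]
The function $y=\Phi'/\Phi$ satisfies
\[
\frac3{2s}+\frac2{K-s}\le y\le\frac2{s(1-s/K)},\qquad y'\ge-\frac2{s^2}\ge-\frac89y^2 .
\]
Moreover $\partial_t\Phi=2\lambda^{-1}\Phi\,s/(1-s/K)$. Considering $s\le\kappa$ and $s\ge\kappa$
separately, we see that $s/(1-s/K)\le C(\kappa+\Phi^{2/3})$. Therefore
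\begin{equation}\label{Phi}
\Phi'^2\le9\Phi\Phi'',\qquad0\le\partial_t\Phi\le\lambda^{-1}Ks\Phi',\qquad
\partial_t\Phi+8\pi s^2\Phi'\le C\lambda^{-1}(\kappa\Phi+\Phi^{5/3}).
\end{equation}

Let $L(t)>0$ be a smooth function, chosen below. For $\sigma\in[1,2]$ let $M=M_\sigma(t,v)\in(0,K)$
be the solution of $\omega\Phi'(M)=\sigma L$. Set
\[
\beta^\sigma=\min_{0\le r\le s,\ r<K}\{\omega\Phi(r)+\sigma L(s-r)\}
=\omega\Phi(u)+\sigma L(s-u),\qquad u=\min(s,M).
\]
Let $\beta$ be the average of $\beta^\sigma$ against a smooth probability density supported in
$[1,2]$. Then $\beta'=L\,\Theta(\omega\Phi'/L)$, where $\Theta(x)$ is the average of
$\min(x,\sigma)$ and $\Phi'=\infty$ for $s\ge K$. The function $\Theta$ is smooth, concave, and
constant for $x\ge2$. So $\beta$ is smooth. Differentiating $\beta=\int_0^s\beta'$, we find that
\[
\partial_t\beta,\qquad\nabla_v\beta,\qquad s\beta'-\beta,\qquad\beta''
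\]
are the averages in $\sigma$ of
\[
\omega\partial_t\Phi(u)+\sigma\dot L(s-u),\qquad\Phi(u)\nabla\omega,\qquad
\omega(u\Phi'(u)-\Phi(u)),\qquad\omega\Phi''\one_{\{s<M\}} .
\]
The matrix $D_v^2\beta$ is the average of $\Phi(u)D^2\omega$ plus the non-positive matrix
$L^{-1}\nabla\omega\otimes\nabla\omega\int_0^s\Phi'^2\Theta''(\omega\Phi'/L)$. Since
\begin{equation}\label{slope}
\omega\Phi(u)\le\omega u\Phi'(u)\le\sigma Lu\le\sigma LK,
\end{equation}
the hypotheses of Proposition \ref{prop:renorm} hold, with $K_*=K(0)$.

\emph{Step 2: the estimate for fixed $\sigma$.} Now let $u=\min(g,M)$ and
\[
Y=\int\omega\Phi(u),\qquad m=\int(g-u),\qquad
Z=\int\omega\Phi''(g)\one_{\{g<M\}}A\nabla g\cdot\nabla g .
\]
We split $g=u+(g-u)$. By \eqref{slope},
\[
\int g\,\omega u\Phi'(u)\le\int\omega u^2\Phi'(u)+\sigma LKm .
\]
Next, $|a|+|\dev a|\le C(1+k)$ with $k=|z|^{-2}\one_{\{|z|<1\}}\in L^1$, and $k*u\le CK^{2/3}$.
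The same splitting, applied to the density generating $A$ and $b$, gives
\[
\int(|A|+|b|)\,\omega\Phi(u)\le CK^{2/3}Y+C\sigma LKm .
\]
On $\{g<M\}$ we have $|\nabla\Phi(u)^{1/2}|^2\le\frac94\Phi''(g)|\nabla g|^2$ by \eqref{Phi}.
Almost everywhere on $\{g\ge M\}$ we have
$\nabla u=\nabla M=-\Phi'\nabla\omega/(\omega\Phi'')$, and hence
$|\nabla\Phi(u)^{1/2}|^2\le C\Phi(u)$. By \eqref{coercive} and the Sobolev inequality,
$\|\jv^{3/4}\Phi(u)^{1/2}\|_6^2\le C(Z+Y)$. Consequently
\[
\int\omega\Phi(u)^{5/3}=\int\jv^{3/2}\Phi(u)\,(\omega\Phi(u))^{2/3}\le CY^{2/3}(Z+Y).
\]
Using \eqref{Phi} once more, we conclude that
$\int(\cF[\beta]-\beta''A\nabla g\cdot\nabla g)$ is at most the average in $\sigma$ of
\begin{equation}\label{slice}
-Z+C_0\lambda^{-1}Y^{2/3}(Z+Y)+C_0(\kappa/\lambda+K^{2/3})Y+\sigma(\dot L+C_1KL)m .
\end{equation}
Here $C_0$ depends only on $c_0$, and $C_1$ is a numerical constant.

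\emph{Step 3: the choice of parameters.} Assume $C_1\lambda<1/2$ and take
\[
L(t)=K(0)^{1/2}\Big(\frac{t_0}{t+t_0}\Big)^{C_1\lambda}.
\]
The last term of \eqref{slice} then vanishes, and $L(t)\to\infty$ as $t_0\to0$ for each $t>0$.
Choose $\eta\le1$ with $C_0\lambda^{-1}(2\eta)^{2/3}\le1$.

Taking $r=\min(s,K(0)/2)$ in the definition of $\beta^\sigma$ shows that
$\beta(0,v,s)\le C\omega\Phi_0(s)$. Since $\int\omega f_0^{3/2}<\infty$, we have
$\int\omega\Phi_0(f_0)\to0$ as $\kappa\to\infty$. So we can fix $\kappa$, independently of $t_0$,
such that $\int\beta(0,v,f_0)\le\eta/4$.

Consider the absolutely continuous function
\[
\mathcal Y(t)=\int\beta(0,v,f_0)+\int_0^t\!\!\int(\cF[\beta]-\beta''A\nabla g\cdot\nabla g).
\]
Since $\beta^\sigma\le2\beta^1\le2\beta$, Proposition \ref{prop:renorm} gives
$Y\le2\int\beta\le2\mathcal Y$ for a.e.\ $t$. As long as $\mathcal Y\le\eta$, \eqref{slice} yields
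\[
\dot{\mathcal Y}\le C\big(\kappa/\lambda+(\lambda/t)^{2/3}\big)\mathcal Y .
\]
Hence $\int\beta(t,v,g(t))\le\eta$ for a.e.\ $t\le\tau'$, where $\tau'\le\lambda/(4\kappa)$ does
not depend on $t_0$.

Finally let $t_0\to0$ along a sequence. We have
\[
\beta\ge L(s-\lambda/t)_+,\qquad
\beta\ge\min_{0\le r\le s}\{\omega\Phi_0(r)+L(s-r)\},
\]
and the last minimum tends to $\omega\Phi_0(s)$. Therefore $g(t)\le\lambda/t$ and
$\int\omega\Phi_0(g(t))\le1$. As $\kappa\le\lambda/t$, this gives \eqref{critical} for a.e.\ $t$,
and then for all $t$ by weak continuity.
\end{proof}

\subsection{Uniqueness}

We estimate the difference of two solutions in $\dot H^{-1}$. A negative Sobolev norm is also used
in \cite{GuS}.

\begin{proposition}\label{prop:unique}
Two H-solutions $f,g$ with the same datum $f_0\in\cX$, $\jv^3f_0\in L^{3/2}$, coincide on some
interval $[0,\tau']$ with $\tau'>0$.
\end{proposition}

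\begin{proof}
Both solutions satisfy \eqref{critical}. Put $K=\lambda/t\ge1$. In this proof, constants written
$C$ or $C_2$ depend only on $c_0$ and on the energy. From \eqref{critical},
$\|\jv^{3/2}f\|_3^2\le CK$. Moreover
\[
\int_{|z|<1}\frac{g(w)}{|z|^2}\,dw\le CK^{1/3}\|g\|_{L^2(B(v,1))}^{2/3}\le CK^{1/2}\jv^{-3/2},
\qquad\int_{|z|\ge1}\frac{g(w)}{|z|^2}\,dw\le C\jv^{-2}.
\]
The first estimate comes from splitting the integral at an optimal radius, and the second from the
energy bound. Thus
\begin{equation}\label{Lam}
\Lambda_f+\Lambda_g\le CK^{1/2}\jv^{-3/2}.
\end{equation}

Let $h=f-g$, $U=(-\Delta)^{-1}h$ and $E=\|\nabla U\|_2^2$. Then
\[
\partial_th=\dev\dev F-2\dev G,
\]
where
\[
F=A_ff-A_gg=A_gh+A_hf,\qquad G=b_ff-b_gg=b_gh+b_hf .
\]
By \eqref{coeff}, \eqref{critical} and \eqref{Lam}, $\|F\|_2\le CK^{1/2}$ and
$\|G\|_2\le CK^{3/4}$. Also $\|D^2U\|_2=\|h\|_2\le CK^{1/4}$. Integrating the equation from $0$ to
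$t$ and testing it with $U(t)$, we get $E\le Ct^{1/4}+Ct^{1/4}E^{1/2}$. Hence
\begin{equation}\label{start}
E(t)\le Ct^{1/4}.
\end{equation}

Locally in $t>0$, $\nabla U$ is bounded in $H^1$ and $\partial_t\nabla U$ is bounded in $H^{-1}$.
So $E$ is absolutely continuous there, and
\[
\tfrac12\dot E=\int F:D^2U+2\int G\cdot\nabla U .
\]
Since $h=-\Delta U$, two integrations by parts give
\[
\int h\,A_g:D^2U\le-\sum_k\int A_g\nabla\partial_kU\cdot\nabla\partial_kU
+C\int\Lambda_g|\nabla U||D^2U| .
\]
We have $b_h=8\pi\nabla U$. As $\hat a(\xi)=8\pi\,\xi\otimes\xi/|\xi|^4$, we also have
$\|A_h\|_6\le C\|\nabla A_h\|_2\le CE^{1/2}$. Put $P=\|\jv^{-3/2}D^2U\|_2$. By \eqref{coercive} and
\eqref{Lam},
\begin{align*}
\tfrac12\dot E+c_0P^2&\le C\big(\|\jv^{3/2}\Lambda_g\|_\infty+\|\jv^{3/2}f\|_3\big)E^{1/2}P
+16\pi\|f\|_\infty E\\
&\le C(KE)^{1/2}P+CKE .
\end{align*}
Hence $\dot E\le C_2\lambda E/t$. Choose $\lambda$ with $C_2\lambda<1/4$. Then $t^{-C_2\lambda}E$ is
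non-increasing, and by \eqref{start} it tends to $0$ as $t\to0$. So $E=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
Let $f_0$ satisfy one of the two conditions. Let $f$ be the solution of Lemma \ref{lem:exist}, and
let $g$ be any H-solution on $[0,T]$ with the same datum. They coincide on an initial interval, by
Corollary \ref{cor:bounded} and (A) in the first case and by Proposition \ref{prop:unique} in the
second. Let $[0,t_*]$ be the largest such interval. If $t_*<T$, then $g(t_*)=f(t_*)$ is bounded,
and Corollary \ref{cor:bounded} and (A) extend the equality beyond $t_*$. Hence $t_*=T$ and
$f_0\in\cU$.

Bounded densities are dense in $\cX$, so $\cU$ is dense. The $G_\delta$ property follows from a
classical argument. Fix a distance metrizing weak convergence. For integers $T,m$, let
$d_{T,m}(f_0)$ be the diameter, for the corresponding uniform distance on $[0,T]$, of the set of
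H-solutions with datum $f_0$ and $\int_0^TD\le m$. We set it equal to $0$ if this set is empty.
By Lemma \ref{lem:compact}, $d_{T,m}$ is upper semicontinuous on $\cX$. Therefore
$\cU=\bigcap_{T,m,k}\{d_{T,m}<1/k\}$ is a $G_\delta$ set.
\end{proof}

\subsection{Convergence}

We now turn to the particle system. The momentum $\int vf_1^N(t)$ is constant, and
\begin{gather}
\int|v|^2f_1^N(t)=\int|v|^2f_1^N(0)+6\nu_Nt,\label{Nenergy}\\
S(W^N(t))+\frac{N-1}N\int_s^tD_N\le S(W^N(s)),\qquad0\le s\le t,\label{Nentropy}
\end{gather}
where $D_N=\frac12\int\alpha_N|z|^{-3}|XW^N|^2/W^N$. For $\nu_N>0$ these are the usual computations
for a uniformly parabolic equation; see \cite[Section 2.1]{MPS}. The case $\nu_N=0$ follows by
letting the viscosity vanish at fixed $N$. Since the energy bounds $S$ from below,
$\int_0^TD_N\le C_T$.

The next statement is the compactness theorem of \cite{MPS}, supplemented by a dissipation bound.
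We recall the short argument.

\begin{proposition}\label{prop:compact}
Under assumptions 1 and 2, every subsequence has a further subsequence along which all the
$f_j^N$ converge weakly, locally uniformly in time, to an admissible solution of \eqref{hier}.
Along it,
\begin{equation}\label{lsc}
\sup_j\cD(f_j(t))\le\liminf D_N(t).
\end{equation}
\end{proposition}

\begin{proof}
Test \eqref{master} with $\varphi\in C_c^\infty(\R^{3j})$. Let $z_{kl}$ and $X_{kl}$ be the
analogues of $z$ and $X$ for the pair $(k,l)$. In the term of this pair, the symmetry of $W^N$
allows us to replace $\varphi$ by its symmetrization $\tilde\varphi$ in $(v_k,v_l)$. This satisfies
$|X_{kl}\tilde\varphi|\le C_\varphi|z_{kl}|\min(1,|z_{kl}|)$. For a cut-off
$\theta=\theta(|z_{kl}|)$ we thus have
\[
\Big|\int\theta\alpha_N|z_{kl}|^{-3}(X_{kl}\cdot X_{kl}\varphi)\,W^N\Big|^2
\le C_\varphi D_N\sup_r\big(\theta(r)^2\min(r,1/r)\big).
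\]
With $\theta=1$, this gives equicontinuity in time. It also shows that the pairs with $k,l\le j$
contribute $O(j^2/N)$. Tightness follows from \eqref{Nenergy}, so we can extract a convergent
subsequence by a diagonal argument. With $\theta=\chi_\delta$, we see that the singular part of the
other pairs contributes $O(\delta^{1/2})$, uniformly in $N$. What remains has a bounded continuous
integrand and passes to the limit. This proves \eqref{weak}.

For each $\Psi$ in \eqref{defD} and $N$ large, $\alpha_N=1$ on the support of $\Psi$. Hence
$\int(2X\cdot\Psi-|z|^3|\Psi|^2)f_j^N\le2D_N$. This gives \eqref{lsc}, and Fatou's lemma gives the
dissipation bound.
\end{proof}

We shall use the superposition principle of Ambrosio and Trevisan \cite[Theorem 7.1]{AT}, which
reads as follows. Let $\mu_t$, $t\in[0,T]$, be a weakly continuous curve of probability measures
on $\R^\infty$. Let $c=(c_n)$ be a Borel field with $\int_0^T\int|c_n|\,d\mu_t\,dt<\infty$ for
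each $n$. Assume that $\frac d{dt}\int F\,d\mu_t=\int c\cdot\nabla F\,d\mu_t$ for all smooth
cylindrical functions $F$. Then the $\mu_t$ are the time marginals of a probability measure on
continuous curves which solve $\dot x_n=c_n(x)$ for all $n$, in the integral sense.

\begin{proposition}\label{prop:super}
For every admissible solution on $[0,T]$ there is a probability measure $\Pi$ on H-solutions such
that $f_j(t)=\int g(t)^{\otimes j}\,\Pi(dg)$ for all $j$ and $t$.
\end{proposition}

\begin{proof}
By the Hewitt--Savage theorem, $f_j(t)=\int g^{\otimes j}\pi_t(dg)$ for a unique probability
measure $\pi_t$, which is weakly continuous in $t$. We claim that
\begin{equation}\label{affine}
\int D(g)\,\pi_t(dg)\le\sup_j\cD(f_j(t)).
\end{equation}
(A statement of this type is proved in \cite{T1} under a Fisher information bound.) Let $g$ have
law $\pi_t$ and, given $g$, let $V_1,V_2,\dots$ be independent with law $g$. The conditional law of
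$(V_1,V_2)$ given $V_3,\dots,V_j$ is
\[
G_j=\mathbb E[\,g\otimes g\mid V_3,\dots,V_j\,].
\]
By the law of large numbers, $g$ is a function of $(V_i)_{i\ge3}$. So $G_j\to g\otimes g$ weakly,
almost surely, by martingale convergence. We may assume that the right-hand side of \eqref{affine}
is finite. Disintegrating $Xf_j=qf_j$ gives $XG_j=q(\cdot,V_3,\dots,V_j)G_j$ almost surely, and
hence $\mathbb E\,\cD(G_j)\le\cD(f_j(t))$. Lower semicontinuity and Fatou's lemma prove
\eqref{affine}.

Let $(\varphi_n)\subset C_c^\infty(\R^3)$ be dense for the $C^2$ norm. The map
$\iota(g)=(\int\varphi_ndg)_n$ identifies the sub-probability measures, with the vague topology,
with a compact subset of $\R^\infty$. Set $c_n(\iota(g))=Q(g,\varphi_n)$ if $g$ is a probability
measure with $D(g)<\infty$, and $c_n=0$ elsewhere. By \eqref{Qbound} and \eqref{affine}, $c_n$ is
integrable with respect to $\mu_t=\iota_\#\pi_t$ and time.

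Apply \eqref{weak} to $\varphi_{n_1}\otimes\dots\otimes\varphi_{n_j}$, and use \eqref{Qbound} to
let $\delta\to0$. This gives the continuity equation for $F=x_{n_1}\cdots x_{n_j}$. It extends to
smooth cylindrical $F$, since polynomials are dense in $C^1$ on compact sets.

The superposition principle now gives a measure on curves. Almost every curve stays in the compact
range of $\iota$, and so is a vaguely continuous curve $g(t)$ of sub-probability measures. By
Fubini's theorem and \eqref{affine}, almost surely $g(t)$ has mass one for $t=0$ and for a.e.\ $t$,
the initial energy is finite, and $\int_0^TD(g(t))\,dt<\infty$. The equation
$\frac d{dt}\int\varphi\,g=Q(g,\varphi)$ holds for each $\varphi_n$, and by \eqref{Qbound} for all
$\varphi\in C_c^\infty$. Taking $\varphi=\chi_R(|v|)$ and $R\to\infty$ shows that the mass is one
at all times. So $g$ is an H-solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
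The family $(f^{\otimes j})_j$ is admissible. Conversely, if an admissible solution has datum
$(f_0^{\otimes j})_j$, then $\pi_0=\delta_{f_0}$. Since $f_0\in\cU$, this forces $\Pi=\delta_f$.
All the limit points given by Proposition \ref{prop:compact} therefore coincide, and the whole
sequence converges.
\end{proof}

\subsection{End of the proof}

Assume now the hypotheses of part (iii). Since $f_0\in\cU$, $f$ is the solution of Lemma
\ref{lem:exist}. We first treat bounded time intervals, then the behaviour of $f$ at infinity.

\begin{lemma}\label{lem:finite}
We have $H(f(t))+\int_0^tD(f)=H(f_0)$ for all $t$. The convergence in part (iii) holds uniformly
on bounded time intervals.
\end{lemma}

\begin{proof}
On $[t_1,t_2]\subset(0,\infty)$ the functions $f$, $A_f$ and $b_f$ are bounded, and
$\nabla f\in L^2_{loc}$ by Lemma \ref{lem:coercive}. So the usual chain rule applies to
$\chi_R(|v|)\beta(f)$ with $\beta(s)=(s+\delta)\log(s+\delta)-\delta\log\delta$. Here
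$s\beta'-\beta$ increases to $s$ as $\delta\to0$. Letting $R\to\infty$ and then $\delta\to0$, we
get
\[
H(f(t_1))-H(f(t_2))=\int_{t_1}^{t_2}\!\!\int\Big(\frac{A_f\nabla f\cdot\nabla f}f-8\pi f^2\Big)
=\int_{t_1}^{t_2}D(f).
\]
The last equality follows by expanding the square in $D$ and using
$\iint\nabla f(v)\cdot a(z)\nabla f(w)=8\pi\int f^2$. The entropy is weakly lower semicontinuous
on sets of bounded energy. Letting $t_1\to0$, we deduce $H(f(t))+\int_0^tD(f)\ge H(f_0)$.

Let $t_N\to t$. By \eqref{Nentropy}, \eqref{lsc} and Fatou's lemma,
\[
\limsup S(W^N(t_N))\le H(f_0)-\int_0^tD(f)\le H(f(t)).
\]
On the other hand $j^{-1}H(f_j^N)\le S(W^N)$ by subadditivity, and
$\liminf j^{-1}H(f_j^N(t_N))\ge H(f(t))$ by part (ii). So all these quantities converge to
$H(f(t))$, and the entropy identity holds.

We conclude as in \cite{FHM}. Suppose that $G_n\to G$ weakly, with bounded energy, and that
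$H(G_n)\to H(G)$. Then Pinsker's inequality and lower semicontinuity give
\[
c\|G_n-G\|_{L^1}^2\le H(G_n)+H(G)-2H\big(\tfrac12(G_n+G)\big)\to0 .
\]
Apply this to $f_j^N(t_N)$ and to $f(t_N)^{\otimes j}$. The same argument works along any
subsequence, so the convergence is uniform on bounded intervals.
\end{proof}

Let $\cM$ be the Maxwellian with the mass, momentum and energy of $f_0$. Convergence to $\cM$ is
known under additional moment assumptions \cite{CDH}. To do without them, we must show that no
energy escapes to infinity.

\begin{lemma}\label{lem:tail}
There is a constant $C$, depending only on a bound for the energy of the probability measure $g$,
such that for $R\ge R_0\ge C$
\[
\int_{|v|\ge2R_0}|v|^2\min\Big(1,\frac{R^3}{|v|^3}\Big)dg\le C\big(R^3D(g)+R_0^{-2}\big).
\]
\end{lemma}

\begin{proof}
Let $\theta(r)=(1-\chi_{R_0}(r))R^3(R^2+r^2)^{-3/2}$ and
$\Psi=\theta(|v|)\chi_\varrho(|w|)\,v\times w$, where $R_0\ge4\varrho$. After a cut-off in $|z|$,
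$\Psi$ can be used in \eqref{defD}. Since $z\times v=z\times w=v\times w$ and
$X\cdot(v\times w)=-2(|v|^2-|w|^2)$, we have
\begin{align*}
-X\cdot\Psi&=2(|v|^2-|w|^2)\theta\chi_\varrho
-|v\times w|^2\Big(\frac{\theta'\chi_\varrho}{|v|}-\frac{\theta\chi_\varrho'}{|w|}\Big)\\
&\ge\theta|v|^2\Big(\frac32\chi_\varrho-C\one_{\{|w|\ge\varrho\}}\Big)
-C\varrho^2\one_{\{|v|\ge R_0\}} .
\end{align*}
Fix $\varrho$ so large, in terms of the energy, that the last bracket has $g$-integral at least
$1$. We also have $|z|^3|\Psi|^2\le C\theta^2|v|^5\le CR^3\theta|v|^2$. So
$y=\int\theta|v|^2dg$ satisfies $y\le CR_0^{-2}+C(D(g)R^3y)^{1/2}$, which gives the claim.
\end{proof}

\begin{proposition}\label{prop:equilibrium}
$H(f(t))\to H(\cM)$ as $t\to\infty$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:finite}, $H(f(t))$ is non-increasing and $\int_0^\infty D(f)<\infty$. Let
\[
\varphi=|v|^2\chi_R(|v|),\qquad e_R(t)=\int(|v|^2-\varphi)f(t).
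\]
Since the energy is conserved, $\dot e_R=-Q(f,\varphi)$. We have $\nabla\varphi=\vartheta(|v|)v$,
where $\vartheta$ is bounded, constant on $[0,R]$, and $|\vartheta'(r)|\le C/r$. Hence
$X\bar\varphi=(\vartheta(|v|)-\vartheta(|w|))\,z\times w$. For $|w|\le|v|$ this gives
\[
|z|^{-3}|X\bar\varphi|^2\le C\frac{|w|^2}{|z|}\min\Big(1,\frac{|z|}{|v|}\Big)^2\one_{\{|v|\ge R\}}
\le C\frac{|w|^2}{|v|}\one_{\{|v|\ge R\}} ,
\]
and the case $|v|\le|w|$ is symmetric. By Lemma \ref{lem:tail} with $R_0=R/2$, we get for $R$ large
\[
|\dot e_R|\le CD(f)^{1/2}\Big(\int_{|v|\ge R}\frac f{|v|}\Big)^{1/2}\le C\big(D(f)+R^{-5}\big).
\]

For each integer $n$, choose $R_n\ge n$ with $e_{R_n}(n)\le1/n$. Then choose
$t_n\in[n,n+R_n^4]$ with $D(f(t_n))\le CR_n^{-4}$. The last estimate shows that
$e_{R_n}(t_n)\to0$. Lemma \ref{lem:tail} with $R=R_n$ now gives
\[
\limsup_n\int_{|v|\ge2R_0}|v|^2f(t_n)\le CR_0^{-2}.
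\]
So a subsequence of $f(t_n)$ converges weakly to some $f_\infty\in\cX$ with the same momentum and
energy as $f_0$, and $D(f_\infty)=0$. By \eqref{score}, $\log f_\infty$ is locally Lipschitz. The
relation $z\times(\nabla\log f_\infty(v)-\nabla\log f_\infty(w))=0$ then forces $f_\infty=\cM$, as
is classical.

By Lemma \ref{lem:coercive}, $I(f(t_n))$ is bounded. Hence a further subsequence converges almost
everywhere, and $\int\jv^{-9}f(t_n)^3$ is bounded. Interpolating with the energy, we see that
$f(t_n)$ is bounded in $L^{15/11}$. Therefore $H(f(t_n))\to H(\cM)$, and the monotonicity of the
entropy completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (iii)]
For large times we use the monotonicity of the entropy, as in \cite{FW2}. Since $\log\cM$ is a
quadratic polynomial, \eqref{Nenergy} gives $\int f_1^N(t)\log\cM\to H(\cM)$, uniformly for
$t\le T_N$. Fix $t_1$. For $t_1\le t\le T_N$, subadditivity, \eqref{Nentropy} and Lemma
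\ref{lem:finite} give
\begin{align*}
0\le\frac1j\int f_j^N(t)\log\frac{f_j^N(t)}{\cM^{\otimes j}}
&\le S(W^N(t))-H(\cM)+o(1)\\
&\le H(f(t_1))-H(\cM)+o(1),
\end{align*}
uniformly in $t$. For $t\ge t_1$ we also have
\[
0\le\int f(t)\log\frac{f(t)}\cM=H(f(t))-H(\cM)\le H(f(t_1))-H(\cM).
\]
By Proposition \ref{prop:equilibrium}, $H(f(t_1))-H(\cM)$ is arbitrarily small for $t_1$ large.
Pinsker's inequality then controls the interval $[t_1,T_N]$, and Lemma \ref{lem:finite} controls
$[0,t_1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The first two assertions are Propositions \ref{prop:compact} and \ref{prop:super}. For the last
one, let $g$ be an H-solution with datum $f_0$, and let $m_k(t)=\int\jv^kg(t)$. For $k\ge3$ and
$\varphi=\jv^k\chi_R(|v|)$, we have $|D^2\varphi|\le C\jv^{k-2}$. Hence
$|Q_1(g,\varphi)|\le Cm_{k-2}$ and
\[
|(Q-Q_1)(g,\varphi)|\le CD(g)^{1/2}\Big(\iint_{|z|\le2}\jv^{2k-4}dg\,dg\Big)^{1/2}
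\le CD(g)^{1/2}m_{k-2}.
\]
Letting $R\to\infty$ and taking $k=3,5,7,9$ in turn, we find that $m_9$ is bounded on $[0,T]$.
For almost every small $s>0$ we have $I(g(s))<\infty$. By the H\"older and Sobolev inequalities,
\[
\int\jv^{9/2}g(s)^{3/2}\le\Big(\int\jv^{-9}g(s)^3\Big)^{1/4}m_9(s)^{3/4}<\infty .
\]
So $g(s)\in\cU$, and from time $s$ on, $g$ is the solution given by Lemma \ref{lem:exist}. Since
$s$ can be taken arbitrarily small, $g$ is bounded on $[\tau,T]\times\R^3$ for every $\tau>0$. In
particular $g(t)\in\cU$ for all $t>0$, which gives the statement on later times.
\end{proof}

We end with a comment on what remains open. By Theorem \ref{thm:general}, for data with nine
moments, propagation of chaos can fail only if two solutions that are bounded at positive times
branch from $f_0$ at time zero. Whether this can happen for some $f_0\in L\log L$ outside the
critical class is a question about the Landau equation alone, and we have not settled it.

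\begin{thebibliography}{99}

\bibitem{AT} L. Ambrosio and D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity
equations in metric measure spaces}, Anal. PDE \textbf{7} (2014), 1179--1234.

\bibitem{CDH} K. Carrapatoso, L. Desvillettes and L. He, \emph{Estimates for the large time
behavior of the Landau equation in the Coulomb case}, Arch. Ration. Mech. Anal. \textbf{224}
(2017), 381--420.

\bibitem{CG} J. A. Carrillo and S. Guo, \emph{From Fisher information decay for the Kac model to
the Landau-Coulomb hierarchy}, arXiv:2502.18606.

\bibitem{D} L. Desvillettes, \emph{Entropy dissipation estimates for the Landau equation in the
Coulomb case and applications}, J. Funct. Anal. \textbf{269} (2015), 1359--1403.

\bibitem{DGGL} L. Desvillettes, W. Golding, M. P. Gualdani and A. Loher, \emph{Production of the
Fisher information for the Landau-Coulomb equation with $L^1$ initial data}, arXiv:2410.10765.

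\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory
and Sobolev spaces}, Invent. Math. \textbf{98} (1989), 511--547.

\bibitem{FW1} X. Feng and Z. Wang, \emph{Kac's program for the Landau equation}, arXiv:2506.14309.

\bibitem{FW2} X. Feng and Z. Wang, \emph{Quantitative Kac's particle approximation for the Landau
equation with Coulomb interactions}, arXiv:2612.05077.

\bibitem{F} N. Fournier, \emph{Uniqueness of bounded solutions for the homogeneous Landau equation
with a Coulomb potential}, Comm. Math. Phys. \textbf{299} (2010), 765--782.

\bibitem{FHM} N. Fournier, M. Hauray and S. Mischler, \emph{Propagation of chaos for the 2D viscous
vortex model}, J. Eur. Math. Soc. \textbf{16} (2014), 1423--1466.

\bibitem{GGL} W. Golding, M. Gualdani and A. Loher, \emph{Global smooth solutions to the
Landau-Coulomb equation in $L^{3/2}$}, arXiv:2401.06939.

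\bibitem{GGIV} F. Golse, M. P. Gualdani, C. Imbert and A. Vasseur, \emph{Partial regularity in time
for the space-homogeneous Landau equation with Coulomb potential}, Ann. Sci. \'Ec. Norm. Sup\'er.
\textbf{55} (2022), 1575--1611.

\bibitem{GuS} M. P. Gualdani and W. Sun, \emph{Uniqueness for the homogeneous Landau-Coulomb
equation in $L^{3/2}$}, preprint (2025).

\bibitem{GS} N. Guillen and L. Silvestre, \emph{The Landau equation does not blow up}, Acta Math.
\textbf{234} (2025), 315--375.

\bibitem{HJL} L.-B. He, J. Ji and Y. Luo, \emph{Existence, uniqueness and smoothing estimates for
spatially homogeneous Landau-Coulomb equation in $H^{-1/2}$ space with polynomial tail},
arXiv:2412.07287.

\bibitem{Ji} S. Ji, \emph{Dissipation estimates of the Fisher information for the Landau equation},
arXiv:2410.09035.

\bibitem{Kac} M. Kac, \emph{Foundations of kinetic theory}, Proc. Third Berkeley Symposium on
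Mathematical Statistics and Probability, vol. III (1956), 171--197.

\bibitem{MPS} E. Miot, M. Pulvirenti and C. Saffirio, \emph{On the Kac model for the Landau
equation}, Kinet. Relat. Models \textbf{4} (2011), 333--344.

\bibitem{T1} C. Tabary, \emph{Propagation of chaos for the Landau equation with very soft and
Coulomb potentials}, arXiv:2506.15795.

\bibitem{T2} C. Tabary, \emph{Weak-strong uniqueness for the Landau equation by a relative entropy
method}, arXiv:2505.21120.

\bibitem{V} C. Villani, \emph{On a new class of weak solutions to the spatially homogeneous
Boltzmann and Landau equations}, Arch. Ration. Mech. Anal. \textbf{143} (1998), 273--307.

\bibitem{Xu} L. Xu, \emph{Macroscopic $L^\infty$ bounds for the homogeneous Landau--Coulomb
equation}, arXiv:2611.17000.

\end{thebibliography}

\end{document}
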